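\documentclass[a4paper,reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.25in]{geometry}
\usepackage{hyperref}

\newcommand{\BC}{\mathbb{C}}\newcommand{\BE}{\mathbb{E}}\newcommand{\BF}{\mathbb{F}}
\newcommand{\BQ}{\mathbb{Q}}\newcommand{\BV}{\mathbb{V}}\newcommand{\BX}{\mathbb{X}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\CE}{\mathcal{E}}\newcommand{\CI}{\mathcal{I}}\newcommand{\CJ}{\mathcal{J}}
\newcommand{\CN}{\mathcal{N}}\newcommand{\CO}{\mathcal{O}}\newcommand{\CP}{\mathcal{P}}
\newcommand{\CS}{\mathcal{S}}\newcommand{\CV}{\mathcal{V}}\newcommand{\CX}{\mathcal{X}}
\newcommand{\CZ}{\mathcal{Z}}
\newcommand{\fkd}{\mathfrak{d}}\newcommand{\fkl}{\mathfrak{l}}
\newcommand{\LN}{{}^{\mathbb{L}}\!\mathcal{N}}
\newcommand{\hor}{\mathrm{hor}}\newcommand{\ver}{\mathrm{ver}}\newcommand{\red}{\mathrm{red}}
\newcommand{\pair}[1]{\langle #1\rangle}\newcommand{\wt}{\widetilde}\newcommand{\ov}{\overline}
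\newcommand{\del}{\operatorname{\partial Orb}}
\DeclareMathOperator{\Orb}{Orb}\DeclareMathOperator{\Int}{Int}\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Fil}{Fil}\DeclareMathOperator{\Spf}{Spf}\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\val}{val}\DeclareMathOperator{\vol}{vol}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\qlog}{qlog}\DeclareMathOperator{\ev}{ev}\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\U}{U}\DeclareMathOperator*{\Avg}{Avg}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

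\begin{document}

\title{The Arithmetic Fundamental Lemma as an identity of cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We lift the arithmetic fundamental lemma over a general $p$-adic field, $p$ odd, from an identity of numbers to an identity of $1$-cycles. The derivative of the orbital integral is split into two explicit terms, and these are matched separately with the horizontal and the vertical part of the derived fixed point locus. The second term determines the vertical part up to rational equivalence. To prove this, we identify the rational Chow group of vertical $1$-cycles on the unitary Rapoport--Zink space with the spherical vectors in a Weil representation.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\subsection{Main results}\label{ss:main}
Throughout, $p$ is an odd prime, $F_0$ is a finite extension of $\BQ_p$ with residue cardinality $q$, and $F$ is its unramified quadratic extension. Let $\CN$ be the unitary Rapoport--Zink (RZ) space of signature $(n-1,1)$ and $\BV$ its hermitian space of special homomorphisms. A vector $0\neq u\in\BV$ defines a Kudla--Rapoport divisor $\CZ(u)$, and $g\in\U(\BV)$ defines a derived fixed point locus $\LN^g$. The arithmetic fundamental lemma (AFL) states that
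\begin{equation}\label{eq:AFL}
\del(\gamma,w)=-\big(\CZ(u)\cdot\LN^g\big)\log q
\end{equation}
whenever $(g,u)$ is regular semisimple and matches $(\gamma,w)$. Here $\gamma\in\GL_n(F)$ satisfies $\gamma\ov\gamma=1$, and $w=(w_1,w_2)$ consists of a column and a row vector over $F_0$, cf.\ \S\ref{s:orb}. The conjecture goes back to W.~Zhang \cite{Z12}, who proved it for $F_0=\BQ_p$ and $p\geq n$ \cite{Z19}. Mihatsch and W.~Zhang \cite{MZ} proved it for all $F_0$ with $q\ge n$, and Z.~Zhang \cite{ZZ} removed the bound on $q$.

Call $g$ \emph{regular} if it has a cyclic vector. These are exactly the elements that occur in \eqref{eq:AFL}. For such $g$ the derived fixed point locus defines a locally finite $1$-cycle
\[
[\LN^g]=\CN^g_\hor+\CN^g_\ver ,
\]
cf.\ \S\ref{ss:cycle}. The first summand is flat over the base. The second lies on the reduced locus $\CN_\red$ and is defined up to rational equivalence. It is a virtual class, since the fixed locus can have large dimension. The AFL records one total intersection number for each $u$, and such numbers do not determine a $1$-cycle, cf.\ Rem.~\ref{rem:CM}. In this paper we determine the cycle itself.

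We first split the analytic side. The algebra $E=F[g]=F[\gamma]$ has a conjugate-linear involution with $g\mapsto g^{-1}$. Let $E_i$, $i\in I$, be those direct factors of $E$ that are fields and are stable under it. Let $E_{0,i}\subset E_i$ be the fixed field, with uniformizer $\varpi_i$, residue cardinality $q_i$ and different $\fkd_i$ over $F_0$. Define $b_i\in E_{0,i}^\times$ by
\[
w_2\,a\,w_1=\tr_{E_{0,i}/F_0}(ab_i),\qquad a\in E_{0,i},
\]
and let $v_i$ be the valuation of $b_i\fkd_i$. For $c\in E_{0,i}^\times$, let $w^{i,c}$ arise from $w$ by multiplying the $i$-th component of $w_2$ by $c/b_i$. With $\Avg$ the average for additive Haar measure, we put
\begin{equation}\label{eq:defhor}
\begin{aligned}
\del^\hor(\gamma,w)&:=-\sum_{i\in I}\log q_i\sum_{k=0}^{v_i}\ \Avg_{c\in\varpi_i^k\fkd_i^{-1}}\Orb(\gamma,w^{i,c}),\\
\del^\ver(\gamma,w)&:=\del(\gamma,w)-\del^\hor(\gamma,w).
\end{aligned}
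\end{equation}

\begin{theorem}\label{thm:A}
For all $n$, all $F_0$ and all matching regular semisimple $(\gamma,w)$ and $(g,u)$,
\[
\del^\hor(\gamma,w)=-\big(\CZ(u)\cdot\CN^g_\hor\big)\log q,\qquad
\del^\ver(\gamma,w)=-\big(\CZ(u)\cdot\CN^g_\ver\big)\log q.
\]
\end{theorem}

Our main result is that the second identity can be solved for the cycle. Let $\BV^{(i)}$ be the hermitian $E$-module obtained from $\BV$ by scaling the form on $E_i\BV$ by $\varpi_i$. If $g$ is semisimple, we fix a small discrete cocompact subgroup $\Gamma$ of its centralizer as in \S\ref{ss:cycle}. It is trivial when the centralizer is compact. A subscript $\Gamma$ denotes coinvariants.

\begin{theorem}[AFL for cycles]\label{thm:B}
Let $g\in\U(\BV)$ be regular.
\begin{enumerate}
\item[(a)] The cycle $\CN^g_\hor$ is the closure, with multiplicity one, of pairwise distinct CM points $z_{\varphi,T}$. Here $i$ runs through $I$, $\varphi$ through the embeddings $E_i\to\ov F$ that extend the conjugation of $F$, and $T$ through the $g$-stable self-dual lattices in $\BV^{(i)}$. The intersection of each single point with $\CZ(u)$ is given by Thm.~\ref{thm:CM}.
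\item[(b)] Let $g$ be semisimple. There is exactly one class $c_\gamma\in\Ch_1(\CN_\red)_\Gamma$ such that
\[
\sum_{a\in\Gamma}\big(\CZ(u)\cdot a\,c_\gamma\big)\log q=-\del^\ver(\gamma,w)
\]
for all cyclic vectors $u$ and matching $(\gamma,w)$. One has
\[
[\LN^g]=\CN^g_\hor+\sum_{a\in\Gamma}a\,c_\gamma .
\]
\item[(c)] In general, on each quasi-compact open subset of $\CN_\red$, the class $\CN^g_\ver$ equals $\CN^{g'}_\ver$ for all $g'$ close to $g$. It is therefore determined by \textup{(b)}.
\end{enumerate}
\end{theorem}

Intersecting the identity in (b) with $\CZ(u)$ gives back \eqref{eq:AFL}. For $n=3$ the vertex lattices form a tree, the irreducible components of $\CN_\red$ are the curves $\CV(\Lambda)$ with $\Lambda$ of type $3$, and the theorem becomes a formula for their multiplicities.

\begin{corollary}\label{cor:3}
Let $n=3$ and let $g$ be regular with compact centralizer. For a vertex lattice $x$ of type $1$, choose a cyclic vector $u\in x$ of unit norm and put $D(x)=-\del^\ver(\gamma,w)/\log q$, where $(\gamma,w)$ matches $(g,u)$. Then the length of $\CN^g$ at the generic point of $\CV(\Lambda)$ is
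\[
\sum_{j\ge0}(-q)^j\Avg_{\mathrm{dist}(x,\Lambda)=2j+1}D(x).
\]
\end{corollary}

For $n\geq4$ we do not give such a closed expression. The class $c_\gamma$ is then the solution of a finite linear system, since it is supported on finitely many $\CV(\Lambda)$ modulo $\Gamma$. For $n\ge5$ the curves $\CV(\Lambda)$ satisfy linear relations, so their coefficients are no longer canonical.

\subsection{Proof of the main results}
The identity \eqref{eq:AFL} and the Jacquet--Rallis fundamental lemma are inputs; we do not reprove them. The idea of separating horizontal from vertical contributions on both sides comes from the proof of the Kudla--Rapoport conjecture by Li and W.~Zhang \cite{LZ}. Two further ingredients are needed here.

The first concerns the map $\theta$ that sends a vertical $1$-cycle $c$ to the function $u\mapsto\CZ(u)\cdot c$. It is shown in \cite{LZ} that $\theta(c)$ is a spherical vector for the Weil representation. In Part~1 we prove that $\theta$ is an \emph{isomorphism} from $\Ch_1(\CN_\red)$ onto the spherical vectors. Surjectivity is an analogue of Howe's lemma on self-dual lattices \cite[Ch.~5]{MVW}. Both injectivity and surjectivity are checked on Jacquet modules.

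The second concerns the horizontal components. In \cite{LZ} these are quasi-canonical lifts, whose intersections are known from \cite{Gr,GK,KR}. Here they have CM by non-maximal orders in fields of any degree, whereas \cite{Ho} and \cite[\S6]{MZ} treat maximal orders. In Part~2 we use the classification of Scholze--Weinstein \cite{SW} to express the multiplicity through the valuation of a point on a Lubin--Tate group. Integral formulas of a similar shape on Lubin--Tate spaces are due to Q.~Li \cite{Li}, and moduli of filtered $p$-divisible groups like the one we use appear in \cite{ZB}.

Part~3 sums over the horizontal components and concludes.

\subsection{Notation}
\begin{itemize}
\item We fix a uniformizer $\pi$ of $F_0$. The completed maximal unramified extension of $F$ is $\breve F$, with residue field $\BF$ and completed algebraic closure $C$. We normalize $\val(\pi)=1$.
\item Lattices in hermitian spaces are $O_F$-lattices, and $L^\vee$ is the dual of $L$. We put $G=\U(\BV)(F_0)$.
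\item Chow groups have $\BQ$-coefficients. The group $\Ch_1(\CN_\red)$ consists of finite sums of curves, modulo rational equivalence on surfaces in $\CN_\red$. Locally finite cycles are viewed in $\varprojlim_U\Ch_1(U_\red)$, where $U$ runs through the quasi-compact open subsets of $\CN$.
\item $\CS(-)$ denotes Schwartz functions. Fourier transforms use an unramified character $\psi$ of $F_0$, the pairing $\tr_{F/F_0}\pair{\ ,\ }$ and the self-dual measure.
\end{itemize}

\part{Vertical cycles}

\section{Unitary RZ spaces}\label{s:RZ}
We follow the conventions of \cite[\S9]{MZ}. The formal scheme $\CN$ is formally smooth of relative dimension $n-1$ over $O_{\breve F}$. It classifies principally polarized strict formal $O_{F_0}$-modules $X$ of relative height $2n$ with an $O_F$-action of signature $(n-1,1)$, together with a framing by a supersingular object $\BX$. Let $\CE$ be the canonical lift of the object $\BE$ of signature $(1,0)$. The space $\BV=\Hom^\circ_{O_F}(\BE,\BX)$ has dimension $n$ and contains no self-dual lattice. The divisor $\CZ(u)$ is the locus where $u$ lifts to a homomorphism $\CE\to X$.

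A vertex lattice is a lattice with $\Lambda\subset\Lambda^\vee\subset\pi^{-1}\Lambda$. Its type $\dim\Lambda^\vee/\Lambda$ is odd. We use the following known results; see \cite{Vo,VW,KR}, and \cite{LZ} for general $F_0$.

\begin{enumerate}
\item[(V1)] For $z\in\CN(\BF)$, the lattice $\Lambda(z)=\Hom_{O_F}(\BE,X_z)$ is a vertex lattice. For $\Lambda$ of type $2d+1$, the reduced locus $\CV(\Lambda)=\{z\mid\Lambda\subset\Lambda(z)\}$ is smooth, projective and irreducible of dimension $d$. It is isomorphic to the variety of $d$-dimensional subspaces of $\BF^{2d+1}$ that are totally isotropic for $\beta_0(x,y)=\sum x_iy_i^q$. The $\CV(\Lambda)$ form a locally finite cover of $\CN_\red$.
\item[(V2)] Let $M_0\oplus M_1$ be the relative covariant Dieudonn\'e module of $X_z$, where $O_F$ acts on $M_0$ through the conjugate embedding, and let $\mathsf V$ be the Verschiebung. Put $A=M_0$, $B=\mathsf VM_1$ and $\tau=\pi\mathsf V^{-2}$. Then $\BV=A[1/\pi]^{\tau=1}$ and $\Lambda(z)=B\cap\BV$. Moreover $\Lambda(z)^\vee\otimes O_{\breve F}$ is the smallest $\tau$-stable lattice that contains $A$.
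\item[(V3)] \cite[Thm.~5.3.2]{LZ} For $s\geq1$, the generalized eigenspace of the $q^{2s}$-Frobenius on the \'etale cohomology $H^{2j}(\CV(\Lambda))$ for the eigenvalue $q^{2sj}$ is spanned by the classes of the $\CV(\Lambda')$, $\Lambda'\supset\Lambda$, of codimension $j$.
\item[(V4)] \cite[Lem.~6.2.1, 6.3.1]{LZ} For $\Lambda$ of type $3$, the number $\CZ(u)\cdot\CV(\Lambda)$ equals
\[
\theta_\Lambda(u):=\begin{cases}1_{\Lambda^\vee}(u)-q^21_\Lambda(u)&\text{if }\pair{u,u}\in O_{F_0},\\0&\text{otherwise,}\end{cases}
\]
and $\widehat{\theta_\Lambda}=-\theta_\Lambda$.
\end{enumerate}

\section{One-cycles and the Weil representation}\label{s:theta}

\subsection{Deligne--Lusztig varieties}
Let $Y=\CV(\Lambda)$ have dimension $d$. The finite unitary group $\mathsf G=\U_{2d+1}(\BF_q)$ acts on it. We first upgrade (V3) to rational equivalence, by a standard argument with the K\"unneth property, cf.\ \cite{To}.

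\begin{lemma}\label{lem:inv}
A numerically trivial class in $\Ch(Y\times Y)$ that is invariant under the diagonal action of $\mathsf G$ is zero.
\end{lemma}
\begin{proof}
Say that $Z$ has the K\"unneth property if $\Ch(Z)\otimes\Ch(S)\to\Ch(Z\times S)$ is surjective for all $S$. This property passes to open subschemes, vector bundles and Grassmann bundles, and it can be checked on the strata of a stratification.

Let $Z$ classify triples $(U,U',\beta)$. Here $U,U'\subset\BF^{2d+1}$ have dimension $d$, and $\beta$ is a form, linear in the first and $q$-linear in the second variable, which vanishes on $U$ and on $U'$. The stratum $\dim U\cap U'=j$ is a vector bundle over an open subset of a tower of Grassmann bundles. So $Z$ has the K\"unneth property, as does the open part $Z^\circ$ where $\beta$ is non-degenerate. By Lang's theorem $h\mapsto h^*\beta_0$ is a $\mathsf G$-torsor over the space of non-degenerate forms. Hence $Z^\circ=(Y\times Y\times\GL_{2d+1})/\mathsf G$, and $\Ch(Z^\circ\times S)=\Ch(Y\times Y\times S)^{\mathsf G}$ for smooth $S$.

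Take $S=Y\times Y$. It follows that the correspondence on $S$ which averages over $\mathsf G$ has the form $\sum a_j\times b_j$. So every invariant class $c$ equals $\sum\deg(b_j\cdot c)\,a_j$.
\end{proof}

\begin{proposition}\label{prop:DL}
The group $\Ch_1(Y)$ is spanned by the $\CV(\Lambda')$ with $\Lambda'\supset\Lambda$ of type $3$. A class $c\in\Ch_1(Y)$ with $\CZ(u)\cdot c=0$ for all $u$ is zero.
\end{proposition}
\begin{proof}
Choose $s$ such that all components of $c$ are defined over $\BF_{q^{2s}}$, and let $\Phi$ be the $q^{2s}$-Frobenius. Then $\Phi_*c=q^{2s}c$. There is a rational polynomial $P$ with $P(q^{2s})=1$ such that $P(\Phi_*)$ projects $H^*(Y)$ onto the generalized $q^{2s}$-eigenspace. By purity this eigenspace lies in $H^{2d-2}(Y)$. By (V3) and Poincar\'e duality, the same projector is induced by a cycle $\sum D_j\times c_j$, where $c_j$ and $D_j$ are rational combinations of subvarieties $\CV(\Lambda')$ of dimension one and codimension one. We may average this cycle over $\mathsf G$. By Lem.~\ref{lem:inv} it is then rationally equivalent to $P(\Phi_*)$, so
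\[
c=\sum_j(D_j\cdot c)\,c_j .
\]
This proves the first claim. A divisor $\CV(\Lambda')\subset Y$ has $\Lambda'=\Lambda+O_Fu$ for some $u$, and $\CZ(u)$ cuts out a positive multiple of it. This proves the second.
\end{proof}

\subsection{The theta isomorphism}
Let $\CS(\BV)^\circ$ be the space of $\BQ$-valued, $O_F^\times$-invariant Schwartz functions $\phi$ that are supported on vectors of integral norm and satisfy $\widehat\phi=-\phi$. By Prop.~\ref{prop:DL} and (V4), the formula $\theta(c)(u)=\CZ(u)\cdot c$ defines a $G$-equivariant map
\[
\theta\colon\Ch_1(\CN_\red)\longrightarrow\CS(\BV)^\circ .
\]

\begin{theorem}\label{thm:theta}
The map $\theta$ is an isomorphism.
\end{theorem}

For the proof we extend scalars to $\BC$. Consider the Weil representation of $G\times H$ on $\CS(\BV)$, where $H=\U(1,1)(F_0)$ and the splitting character is unramified. The Weil constant of $\BV$ is $-1$. Hence $\CS(\BV)^\circ$ is the space of invariants under $K_H=\U(1,1)(O_{F_0})$.

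We use two standard facts on smooth representations \cite{Bo,BK}. First, the Iwahori-fixed vectors inject into the Jacquet module for a minimal parabolic subgroup. Second, the representations generated by their Iwahori-fixed vectors form a Serre subcategory, the \emph{Iwahori block}. It contains all representations induced from representations of a minimal Levi subgroup that are trivial on its maximal compact subgroup. In particular, all Jacquet modules of a non-zero object of the Iwahori block are non-zero.

Write $\BV=\BV_{\rm an}\oplus\bigoplus_{j=1}^r(Fe_j\oplus Fe_j^*)$, with $\BV_{\rm an}$ anisotropic and $e_j,e_j^*$ hyperbolic pairs. The vectors of integral norm in $\BV_{\rm an}$ form a vertex lattice $\Lambda_{\rm an}$ of type $1$. Let $N$ and $N_1$ be the unipotent radicals of the stabilizers of the flag defined by $e_1,\dots,e_r$ and of the line $Fe_1$.

\subsection{Injectivity}
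The representation $\mathsf A=\Ch_1(\CN_\red)_\BC$ lies in the Iwahori block by Prop.~\ref{prop:DL}. Since the Jacquet functor is exact, it is enough to show that $\mathsf A_N\to\CS(\BV)_N$ is injective. Every vertex lattice is $N$-conjugate to some
\[
\Lambda(\xi)=\Lambda_{\rm an}\oplus\bigoplus_j\big(\pi^{\lceil\xi_j\rceil}O_Fe_j\oplus\pi^{-\lfloor\xi_j\rfloor}O_Fe_j^*\big),\qquad\xi\in(\tfrac12\BZ)^r.
\]
This lattice has type $3$ if exactly one coordinate $\xi_j$ is not an integer. We then call the class of $\CV(\Lambda(\xi))$ in $\mathsf A_N$ an \emph{edge} of direction $j$ and position $\xi_j$. The edges span $\mathsf A_N$.

For $m\in\BZ$ consider the $N$-invariant functional
\[
\lambda_{j,m}(\phi)=\int_{F^{j-1}}\phi(a_1e_1+\dots+a_{j-1}e_{j-1}+\pi^me_j)\,da.
\]
By (V4) it kills the edges of direction $<j$. On an edge of direction $j$ its value is, up to a positive constant independent of $m$,
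\begin{equation}\label{eq:lambda}
1_{m\geq\xi_j-1/2}-q^2\,1_{m\geq\xi_j+1/2}.
\end{equation}

\emph{Claim. For $\Lambda=\Lambda(\xi)$ of type $5$, the image of $\Ch_1(\CV(\Lambda))$ in $\mathsf A_N$ has dimension at most $2$.}

The stabilizer of $\Lambda$ in $N$ acts on $\Lambda^\vee/\Lambda$ through a maximal unipotent subgroup $\mathsf N\subset\U_5(\BF_q)$. It suffices to bound the $\mathsf N$-invariants in $\Ch_1(\CV(\Lambda))$. By Prop.~\ref{prop:DL}, $\theta$ embeds this Chow group into the functions on the isotropic vectors of $\Lambda^\vee/\Lambda$. The image is spanned by the functions $1_{l^\perp}-q^21_l$ for isotropic lines $l$. Each of these is invariant under scalars and has sum zero over every isotropic plane. The group $\mathsf N$ has four orbits on isotropic lines, the Bruhat cells. Let $a_1,\dots,a_4$ be the values of an invariant function on them, in increasing order of the cells, and let $a_0$ be its value at $0$. Summing over three coordinate planes gives
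\[
a_1+q^2a_2=a_1+q^2a_3=a_2+q^2a_4=-a_0/(q^2-1).
\]
So $a_1$ and $a_2$ determine the function, which proves the claim.

Let $i<j$ be the two non-integral coordinates of such a $\xi$. Rounding one of them produces two edges of direction $i$ and two of direction $j$. All four are non-zero by \eqref{eq:lambda}. The functional $\lambda_{j,\xi_j-1/2}$ kills the first two and neither of the last two. By the claim, the first two edges are proportional, and the last two are proportional modulo the first.

Let $\mathsf A^{j}\subset\mathsf A_N$ be spanned by the edges of direction $\le j$. Moving one coordinate at a time, we conclude that all edges of direction $j$ with the same position are proportional in $\mathsf A^j/\mathsf A^{j-1}$. The functions \eqref{eq:lambda} of $m$ are linearly independent for distinct positions. Hence the $\lambda_{j,m}$ separate the elements of $\mathsf A^j/\mathsf A^{j-1}$ for every $j$, and $\mathsf A_N\to\CS(\BV)_N$ is injective.

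\subsection{Surjectivity}
If $r=0$, then $\phi\in\CS(\BV)^\circ$ is supported on $\Lambda_{\rm an}$, as is $\widehat\phi$. So $\phi$ is invariant under translation by $\Lambda_{\rm an}^\vee\neq\Lambda_{\rm an}$, and $\phi=0$. Let $r>0$ and argue by induction.

Let $\Omega\subset\BV$ be the isotropic cone. The Jacquet module of $\CS(\BV)$ for $H$ is $\CS(\Omega)$, so restriction embeds $\CS(\BV)^\circ$ into $\CS(\Omega)^{O_F^\times}$. As a representation of $G$, the latter is an extension of the trivial representation by the one induced from $\CS(F^\times/O_F^\times)$ on the stabilizer of $Fe_1$. Hence $\CS(\BV)^\circ$ lies in the Iwahori block, and it suffices to show that the cokernel of $\theta$ has no $N_1$-coinvariants.

Write $\BV=Fe_1\oplus\BV'\oplus Fe_1^*$ and pass to the mixed model \cite[Ch.~2 and 3]{MVW},
\[
\phi^\flat(x,y)(v)=\int_F\phi(ae_1+v+ye_1^*)\,\psi(\tr a\ov x)\,da .
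\]
Thus $\phi^\flat$ is a Schwartz function on $F^2$ with values in $\CS(\BV')$. The group $H$ acts through its standard action on $F^2$ and the Weil representation on $\CS(\BV')$. In particular $\phi^\flat(0)\in\CS(\BV')^\circ$ for $\phi\in\CS(\BV)^\circ$.

The group $N_1$ acts fiberwise over $F^2$. At an anisotropic vector its center acts by a non-trivial character. At $(x,0)$ with $x\neq0$ it acts by multiplication by all additive characters of $\BV'$, so the coinvariants are given by evaluation at $v=0$. Every isotropic vector in $F^2$ is $K_H$-conjugate to some $(x,0)$. Since $N_1$ is a union of compact subgroups, a section vanishes in the coinvariants if it does so in each fiber. We conclude:
\begin{equation}\label{eq:mixed}
\text{if $\phi\in\CS(\BV)^\circ$, $\ \phi^\flat(0)=0$ and $\phi|_{Fe_1}=0$, then $\phi$ is zero in $(\CS(\BV)^\circ)_{N_1}$.}
\end{equation}

For $\Lambda'\subset\BV'$ of type $3$ and $\Lambda=O_Fe_1\oplus\Lambda'\oplus O_Fe_1^*$, we have $\theta_\Lambda^\flat(0)=\theta_{\Lambda'}$. By induction we may therefore change a given $\phi$ by an element of the image of $\theta$ so that $\phi^\flat(0)=0$. Then $\phi|_{Fe_1}$ has integral zero.

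Next take $\Lambda'$ of type $1$ and $\Lambda=\pi^{m+1}O_Fe_1\oplus\Lambda'\oplus\pi^{-m}O_Fe_1^*$. Vectors of integral norm in $\Lambda'^\vee$ lie in $\Lambda'$, so $\theta_\Lambda^\flat(0)=0$. The restrictions of these $\theta_\Lambda$ to $Fe_1$ are $1_{\pi^mO_F}-q^21_{\pi^{m+1}O_F}$, and they span the $O_F^\times$-invariant functions of integral zero. So we can also achieve $\phi|_{Fe_1}=0$. By \eqref{eq:mixed}, the proof of Thm.~\ref{thm:theta} is complete.\qed

\subsection{Periodic cycles}\label{ss:per}
Let $g$ be regular and semisimple. Then $\BV=\BV_0\oplus\bigoplus_j(K_j\times K_j)$, where $\BV_0=\bigoplus_{i\in I}E_i\BV$ and the $K_j\times K_j$ come from the pairs of factors of $E$ that are exchanged by the involution. Choose $a_j\in K_j^\times$ with $|a_j|<1$. Let $\Gamma$ be generated by the elements that act by $(a_j,a_j^{-1})$ on one summand $K_j\times K_j$ and trivially on the others.

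\begin{corollary}\label{cor:per}
A class $c\in\Ch_1(\CN_\red)_\Gamma$ is determined by the finite sums $\sum_{a\in\Gamma}\theta(c)(au)$ for the cyclic vectors $u$ of $g$.
\end{corollary}
\begin{proof}
By Thm.~\ref{thm:theta}, $\Ch_1(\CN_\red)_\BC$ is a $G$-stable direct summand of $\CS(\BV)$. So it is enough to show that the sums detect $\CS(\BV)_\Gamma$. This space is a tensor product over the summands of $\BV$, and cyclic vectors are dense in $\BV_0$. We are reduced to one summand $K_j\times K_j$, with generator $\sigma$.

Suppose that $\sum_{k\in\BZ}\phi\circ\sigma^k$ vanishes at all $(x,y)$ with $xy\neq0$. Define $h=\sum_{k\ge0}\phi\circ\sigma^k$ where $y\ne0$, and $h=-\sum_{k<0}\phi\circ\sigma^k$ where $x\neq0$. These definitions agree on the overlap. The function $h$ is locally constant with bounded support. Near the origin, the first expression depends only on $y$ and the second only on $x$. So $h$ is constant there and extends to a Schwartz function. Finally $\phi=h-h\circ\sigma$.
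\end{proof}

\part{Intersection with CM points}

\section{Horizontal multiplicities}
\subsection{Main result}\label{ss:CM}
Let $K\subset C$ be a finite extension of $\breve F$, let $z\in\CN(O_K)$ and put $X=X_z$. Write $\nu_z(u)\in[0,\infty]$ for the valuation at $z$ of a local equation of $\CZ(u)$. Thus $u$ lifts to a homomorphism over $O_K/a$ if and only if $\val(a)\le\nu_z(u)$.

Fix a generator $t_0$ of the Tate module $T\CE$. Then $T:=TX=\Hom_{O_F}(T\CE,TX)$ is a self-dual hermitian lattice. Conversely, suppose that $X$ is only quasi-polarized. Every self-dual lattice in $TX[1/p]$ is then the Tate module of an isogenous principally polarized object of the same signature, defined over a finite extension of $O_K$.

Let $\fkl\subset\Lie X\otimes C$ be the line on which $F$ acts through the conjugation. The corresponding part of the relative Dieudonn\'e module over $C$ is $\BV\otimes C$, so we get a map $\per\colon\BV\to\fkl$. It commutes with all $O_F$-linear quasi-endomorphisms of $X$. By Grothendieck--Messing theory for strict modules \cite{ACZ}, its kernel consists of the $u$ that lift to quasi-homomorphisms over $O_K$. This gives an isometric embedding
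\begin{equation}\label{eq:per}
\ker(\per)\hookrightarrow T[1/p].
\end{equation}

Now let $\BV=\BV_1\oplus\BV'$ be an orthogonal decomposition. Let $E_1\subset\End_F(\BV_1)$ be a field containing $F$, stable under the adjoint involution, with $\dim_{E_1}\BV_1=1$. Define $E_{0,1},\varpi_1,q_1,\fkd_1$ as in \S\ref{ss:main}, and let $e$ be the ramification index of $E_1/F$. We say that $z$ has \emph{CM by $E_1$} if the action of $E_1\times F$ on $\BV$ lifts to quasi-endomorphisms of $X$, and $E_1$ acts on $\fkl$ through an embedding $\varphi\colon E_1\to C$. Then $\per(\BV')=0$. So $X$ is isogenous to a product $X_1\times(\BV'\otimes\CE)$, and
\[
T[1/p]=\BV_1^\natural\oplus\BV'
\]
for a hermitian line $\BV_1^\natural$ over $E_1$.

For a vector $t$ in a hermitian line over $E_1$, let $(t,t)\in E_{0,1}$ be the value of the $E_1$-valued form whose trace is $\pair{\ ,\ }$. Let $v(t)$ be the normalized valuation of $(t,t)\fkd_1$. The lattices $\{v\ge k\}$ and $\{v\geq-k-1\}$ are dual to each other. Since $T$ is self-dual, $\BV_1^\natural$ is not isometric to $\BV_1$. So $v$ has opposite parities on these two lines. Put $T_k=\{t\in\BV_1^\natural\mid v(t)\ge k\}$, and normalize the Haar measure by $\vol(T_k)=q_1^{-k}$ for those $k$ that are values of $v$ on $\BV_1^\natural$.

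\begin{theorem}\label{thm:CM}
Let $z$ have CM by $E_1$, and let $u=u_1+u'\in\BV_1\oplus\BV'$ with $u_1\neq0$. Then
\[
\nu_z(u)=\frac{1}{e(1+q_1^{-1})}\sum_{k=0}^{v(u_1)}q_1^k\,\vol\{t\in T_k\mid t+u'\in T\}.
\]
\end{theorem}

\begin{remark}\label{rem:CM}
For $\BV'=0$ and $T$ stable under $O_{E_1}$, the right hand side is $\max\{0,(v(u)+1)/2e\}$, in agreement with \cite[\S6.4]{MZ}. In general it is a multiple of the central derivative of the Whittaker function of a standard section, as one expects from \cite{BKY}; we do not need this. The formula does not involve $\varphi$, so distinct horizontal curves can have the same intersection numbers with the $\CZ(u)$.
\end{remark}

\subsection{A one-dimensional $p$-divisible group}
In this subsection $z\in\CN(O_K)$ is arbitrary. We recall some facts on a $p$-divisible group $H$ over $O_C$ from \cite[\S3, \S5]{SW}, cf.\ also \cite{Fa}.
\begin{itemize}
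\item The functor $H\mapsto(TH,\ \Lie H\otimes C\subset TH\otimes C(-1))$ is an equivalence with the category of pairs consisting of a finite free $\BZ_p$-module and such a subspace.
\item The logarithm on the generic fiber $H_\eta$ is an \'etale surjection onto $\Lie H\otimes\mathbb G_a$ with kernel $TH\otimes\BQ_p/\BZ_p$.
\item Let $\wt H=\varprojlim_pH(O_C)$, and let $D(H)$ be the Lie algebra of the universal vector extension, tensored with $C$. There is a map $\qlog\colon\wt H\to D(H)$ that lifts the logarithm. The groups $\wt H$ and $D(H)$ and the map $\qlog$ are functorial for quasi-homomorphisms modulo $p$. The Hodge filtration $\Fil H\subset D(H)$ is spanned by $\qlog(TH)$.
\end{itemize}
Let $Y$ be the $p$-divisible group over $O_C$ attached to $(T,\fkl)$. It has dimension one and maps to $X$. The map identifies $Y_\eta$ with $\log^{-1}(\fkl)\subset X_\eta$. Choose a coordinate $x$ on the identity component $Y^\circ$.

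For $u\in\BV$ put $\wt u=u(t_0)\in\wt X$, and let $u_X\in X(O_C)$ be its image. The element $\qlog(t_0)$ lies in $\Fil\CE$, and the structure embedding $F\subset C$ does not occur in $\Fil\CE$. Therefore
\begin{equation}\label{eq:qlog}
\text{$\qlog(\wt u)$ has no component on which $F$ acts by the structure embedding.}
\end{equation}
In particular $\log u_X\in\fkl$, that is, $u_X\in Y(O_C)$. Put $\mu(u)=\val x(u_X)$ if $u_X\in Y^\circ(O_C)$, and $\mu(u)=0$ otherwise. Let $\Lambda$ be the vertex lattice of the reduction of $z$.

\begin{proposition}\label{prop:mu}
There is a real number $\mu_0>0$ such that $\mu=\mu_0$ on $\Lambda^\vee\smallsetminus\Lambda$ and $\nu_z=\max\{0,\mu-\mu_0\}$ on $\BV$.
\end{proposition}

For the proof, let $\CP$ be the functor over $\Spf O_K$ that classifies extensions $0\to X\to X'\to\CE\to0$ of strict $O_{F_0}$-modules with $O_F$-action, together with an $O_F$-linear quasi-homomorphism $s\colon\CE\to X'$ that splits the extension. The group $\BV$ acts on $\CP$ by $s\mapsto s+u$. Let $y_0\in\CP(O_K)$ be the split extension and $y_u$ its translate by $u$. Then
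\begin{equation}\label{eq:cong}
y_u\equiv y_0\bmod a\quad\Longleftrightarrow\quad\val(a)\le\nu_z(u).
\end{equation}

\begin{lemma}\label{lem:P}
The functor $\CP$ is a formal scheme. The sections $y_u$, $u\in\Lambda^\vee$, lie in an affine open subset $\CP^\circ$ that is $\pi$-adic and smooth of relative dimension one, with irreducible special fiber.
\end{lemma}
\begin{proof}
The splitting is a quasi-isogeny $X\times\CE\to X'$ of height zero. This realizes $\CP$ in the RZ space of the special fiber of $X\times\CE$. Strictness is a closed condition, as is the integrality of the $O_F$-action and of the maps $X\to X'\to\CE$ \cite[Prop.~2.9]{RZ}. Exactness is then an open condition. So $\CP$ is a formal scheme, locally formally of finite type \cite[Thm.~2.16]{RZ}.

Lifting a point along a square-zero ideal $J$ means lifting the relative Hodge filtration of $X'$ compatibly with those of $X$ and $\CE$. For $\CE$ this filtration is a line on which $O_F$ acts through the conjugation. So the lifts form a torsor under the tensor product of $J$ with the module of $O_F$-linear maps from this line to $\Lie X$, which has rank one. Hence the completed local rings of $\CP$ at closed points are power series rings in one variable over $O_K$.

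We now use (V2) for the reduction of $z$. Let $W=(\Lambda^\vee/\Lambda)\otimes\BF$, let $\ov A\subset W$ be the image of $A$, and put
\[
P=\{y\in W\mid\tau y-y\in\ov A\}.
\]
This is a Galois cover of $\ov A$ with group $\Lambda^\vee/\Lambda$. Its quotients of degree $p$ are the Artin--Schreier covers $t^p-t=\lambda$, where $\lambda\ne0$ is a linear form on $\Lambda^\vee/\Lambda$. By (V2) no such $\lambda$ vanishes on $\ov A$. So $P$ is connected, and being smooth it is irreducible.

The Dieudonn\'e module of $\BE$ has a basis $1_0,1_1$ with $\mathsf V1_1=1_0$ and $\mathsf V1_0=\pi1_1$. If $\tau y-y\in A$, then
\[
M_0+M_1+\big\langle1_0-y,\ 1_1-\mathsf V^{-1}y\big\rangle
\]
is stable under $\mathsf V$ and $\pi\mathsf V^{-1}$. For the universal $y$ this is a nilpotent display over the perfection of $P$. By \cite{ACZ} it defines a morphism $P^{\rm perf}\to\CP$. This morphism sends $u\in\Lambda^\vee/\Lambda$ to the reduction of $y_u$, so it is not constant.

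The reductions of these $y_u$ therefore lie on one irreducible component $Z\subset\CP_\red$ of positive dimension. By the shape of the completed local rings, $Z$ is a smooth curve, it meets no other component, and $\pi$ generates an ideal of definition along $Z$. Take for $\CP^\circ$ the restriction of $\CP$ to an affine open subset of $Z$ that contains the finitely many reductions.
\end{proof}

\begin{proof}[Proof of Prop.~\ref{prop:mu}]
For $y=(X',s)$, the image of $s(t_0)$ in $X'$ maps to zero in $\CE$. This defines a morphism $\ev\colon\CP_{O_C}\to X_{O_C}$ with $\ev(u\cdot y)=\ev(y)+u_X$. The argument for \eqref{eq:qlog} shows that $\ev$ maps $\CP(O_C)$ into $Y(O_C)$.

The only $y\in\CP(O_C)$ with $\ev(y)=0$ is $y_0$. Indeed, if $\ev(y)=0$, then $s(T\CE)\subset TX'$. Applying $\qlog$ shows that $s$ respects the Hodge filtrations, so some $p^js$ lifts to a homomorphism over $O_C$. On Tate modules this homomorphism is divisible by $p^j$. So it kills $\CE[p^j]$, and $s$ itself is a homomorphism.

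The generic fiber of $\CP^\circ_{O_C}$ is reduced and connected, so $\ev$ maps it to $Y^\circ_\eta$. Write $x\circ\ev=c\cdot f$, where $c\in C^\times$ and $f$ is a function on $\CP^\circ_{O_C}$ with non-zero reduction. Put $\mu_0=\val(c)$. Since the special fiber is integral, Weierstrass preparation applies to $f$ on every residue disc. As $y_0$ is the only zero, $f$ is a unit times the $m$-th power of a local equation of $y_0$, for some $m\ge1$. By \eqref{eq:cong},
\[
\mu(u)=\mu_0+m\,\nu_z(u)\qquad\text{for }u\in\Lambda^\vee .
\]
In particular $\mu=\mu_0$ on $\Lambda^\vee\smallsetminus\Lambda$, and $\mu_0>0$ because these $u_X$ lie in $Y^\circ$.

Take $u\in\Lambda$ with $\per(u)\neq0$. For large $j$ we have $\mu(p^{j+1}u)=\mu(p^ju)+\val(p)<\infty$. We also have $\nu_z(p^{j+1}u)\geq\nu_z(p^ju)+\val(p)$. Indeed, for $p\mid a$ the obstruction to lifting a homomorphism from $O_K/a$ to $O_K/pa$ is additive and killed by $p$. Hence $m=1$.

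It follows that $\ev$ maps the residue disc of $y_0$ onto the disc $\{\val x>\mu_0\}$. If $u\in\BV$ has $\mu(u)>\mu_0$, then $u_X=\ev(y)$ for some $y$ in that residue disc. Thus $(-u)\cdot y=y_0$, so $y=y_u$ and $u\in\Lambda$. For $u\notin\Lambda^\vee$ we therefore have $\mu(u)\le\mu_0$ and $\nu_z(u)=0$.
\end{proof}

\subsection{The Lubin--Tate computation}
From now on $z$ has CM by $E_1$.

\begin{lemma}\label{lem:LT}
There is an even integer $\delta$, depending only on $X_1$ with its $E_1$-action and quasi-polarization, such that for $u_1\ne0$
\[
\mu(u)=\frac1{e(1+q_1^{-1})}\sum_{k\le v(u_1)+\delta}q_1^k\,\vol\{t\in T_k\mid t+u'\in T\}.
\]
\end{lemma}
\begin{proof}
Let $m$ be a large value of $v$ on $\BV_1^\natural$, so that $T_m\subset T$. Let $Y_m$ be attached to $(T_m,\fkl)$. Since $\fkl$ is the $\varphi$-eigenline, $Y_m$ is the Lubin--Tate $O_{E_1}$-module with $[\varpi_1](x)=\varpi_1x+x^{q_1^2}$, base changed along $\varphi$. The group $Y^\circ$ is its quotient by $(T\cap\BV_1^\natural)/T_m$. The group law of $Y_m$ has coefficients in $O_{E_{0,1}}$. So $\Pi(x)=x^{q_1}$ is a conjugate-linear endomorphism modulo $\varpi_1$, and it acts on $\wt Y_m$ and $D(Y_m)$.

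Write $y\in\wt Y_m$ as a sequence $(y_j)_{j\geq0}$ with $[\varpi_1]y_{j+1}=y_j$. Put
\[
\|y\|=\lim_j q_1^{2j}\val(y_j),\qquad\kappa=\frac{q_1^2}{e(q_1^2-1)}.
\]
The following properties are read off from $[\varpi_1]$. One has $\|\varpi_1y\|=q_1^2\|y\|$ and $\|\Pi y\|=q_1\|y\|$, and units preserve $\|\ \|$. If $\|y\|\neq\|y'\|$, then $\|y-y'\|$ is the smaller of the two. If $\|y\|<\kappa$, then $\val(y_0)=\|y\|$. A generator of $T_m$ has $\|\ \|=\kappa$, so
\[
\|t\|=\kappa\,q_1^{v(t)-m}\qquad\text{for }t\in\BV_1^\natural .
\]

We have $\wt u=\wt u_1+u'$ with $\wt u_1\in\wt Y_m$. The $E_1$-linear map $u_1\mapsto\wt u_1$ is non-zero, since otherwise all of $\BV$ would lift by Prop.~\ref{prop:mu}. We claim that $\Pi\wt u_1\in\BV_1^\natural$.

Both $D(Y_m)$ and $D(X_1)$ are sums of lines indexed by the embeddings $E_1\to C$. Let $\ov\varphi$ be the composite of $\varphi$ with the involution. It does not occur in $\Lie Y_m$, and by the polarization it does not occur in $\Lie X_1$. So both $\ov\varphi$-lines lie in the Hodge filtration, which is spanned by $\qlog(\BV_1^\natural)$. Hence $D(Y_m)\to D(X_1)$ is bijective on them. Since $\ov\varphi$ extends the structure embedding of $F$, \eqref{eq:qlog} shows that $\qlog(\wt u_1)\in D(Y_m)$ has no $\ov\varphi$-component. The operator $\Pi$ exchanges the lines for $\varphi$ and $\ov\varphi$. Thus $\log(\Pi\wt u_1)=0$, which is the claim.

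It follows that $\|\wt u_1\|/\kappa$ is an odd power of $q_1$. Since $v(u_1)-m$ is odd,
\[
\|\wt u_1\|=\kappa\,q_1^{v(u_1)+\delta-m}
\]
for an even $\delta$. It is independent of $u_1$, of $m$, and of $T$ and $\BV'$.

The point $u_X$ lies in $Y^\circ$ exactly if there is a $t\in\BV_1^\natural$ with $t+u'\in T$. If there is none, both sides of the lemma vanish. Otherwise the preimages of $u_X$ in $Y_m(O_C)$ are the points $(\wt u_1-t)_0$, for such $t$ modulo $T_m$. By Weierstrass preparation for the isogeny $Y_m\to Y^\circ$, the sum of their valuations is $\mu(u)$. Choose $m>v(u_1)+\delta$. As $\vol(T_m)=q_1^{-m}$, we obtain
\[
\mu(u)=\kappa\int_{\BV_1^\natural}1_T(t+u')\,q_1^{\min\{v(u_1)+\delta,\ v(t)\}}\,dt .
\]
Now insert $q_1^a=(1-q_1^{-1})\sum_{k\le a}q_1^k$.
\end{proof}

\subsection{Proof of Thm.~\ref{thm:CM}}
It remains to find $\delta$ and $\mu_0$. Both are forced by duality. Define lattices
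\[
L'_k=\{u'\in\BV'\mid(T_k+u')\cap T\neq\emptyset\},\qquad L_k=\{u_1\in\BV_1\mid v(u_1)\geq k-\delta\}\oplus L_k'.
\]
The lattice $L'_k$ is the projection of $T\cap(T_k\oplus\BV')$. Since $T$ is self-dual,
\begin{equation}\label{eq:dual}
(L'_k)^\vee=\BV'\cap(T+T_{-k-1})=L'_{-k-1}.
\end{equation}
On the dense set $u_1\neq0$, Lem.~\ref{lem:LT} says that $\mu=\sum_{k\in\BZ}a_k1_{L_k}$, with
\[
a_k=\frac{q_1^k\vol(T\cap T_k)}{e(1+q_1^{-1})}>0.
\]
By Prop.~\ref{prop:mu}, $\mu_0$ is a positive value of this function. So there is a $j\in\BZ$ with
\begin{equation}\label{eq:j}
\mu_0=\sum_{k<j}a_k,\qquad\Lambda=L_j\subsetneq L_j^\vee\subset L_{j-1}.
\end{equation}

We show that $\delta=0$. In a hermitian line over $E_1$, an inclusion $\{v\ge a\}\subset\{v\geq b\}$ implies $a\geq b-1$. So the $\BV_1$-component of the inclusions in \eqref{eq:j} gives $j-\delta\in\{-1,0\}$. Since $\delta$ depends only on $X_1$, we may compute it with another CM point, on another RZ space. Take for $\BV'$ a copy of $\BV_1^\natural$ with the negative form. For $l\ge|\delta|+2$, take the self-dual lattice
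\[
T=\{(t,t')\in T_{-l-1}\oplus T_{-l-1}\mid t-t'\in T_l\}.
\]
Then $L'_k=T_k$ for $|k|\le l$. The $\BV'$-component of \eqref{eq:j} now gives $j\in\{-1,0\}$ as well. Hence $|\delta|\leq1$, and $\delta=0$ because it is even.

Return to the given point. By \eqref{eq:dual} we have $L_k^\vee=L_{-k-1}$. The strict inclusion in \eqref{eq:j} gives $j\geq0$. If $j\geq1$, then $L_j^\vee\subset L_{j-1}\subset L_0\subset L_0^\vee\subset L_j^\vee$, so $L_0$ would be self-dual. This is impossible in $\BV$. Therefore $j=0$ and $\nu_z=\sum_{k\ge0}a_k1_{L_k}$, which is the asserted formula.\qed

\part{Application to the AFL}

\section{Orbital integrals}\label{s:orb}
Let $S_n=\{\gamma\in\GL_n(F)\mid\gamma\ov\gamma=1\}$. For $\gamma\in S_n$ and $w=(w_1,w_2)\in F_0^n\times(F_0^n)^*$, the pair $(\gamma,w)$ is regular semisimple if $w_1$ and $w_2$ are cyclic for $\gamma$. For a hermitian space $V$ of dimension $n$, a pair $(g,u)\in\U(V)\times V$ is regular semisimple if $u$ is cyclic for $g$. The two match if $\gamma$ and $g$ have the same characteristic polynomial and $w_2\gamma^jw_1=\pair{g^ju,u}$ for all $j$. Put
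\[
\Orb(\gamma,w,s)=\omega(\gamma,w)\int_{\GL_n(F_0)}\mathbf 1(h^{-1}\gamma h,\,h^{-1}w_1,\,w_2h)\,\eta(\det h)\,|\det h|^s\,dh.
\]
Here $\mathbf 1$ is the characteristic function of the integral points, $\eta$ is the character of $F/F_0$, $\omega=\pm1$ is the transfer factor of \cite[\S8.2]{MZ}, and $\GL_n(O_{F_0})$ has volume one. We write $\Orb(\gamma,w)$ and $\del(\gamma,w)$ for the value and the derivative at $s=0$.

\begin{theorem}\label{thm:known}
Let $(\gamma,w)$ match $(g,u)\in\U(V)\times V$.
\begin{enumerate}
\item[(a)] \textup{(Fundamental lemma \cite{BP,ZZ}.)} $\Orb(\gamma,w)$ is the number of $g$-stable self-dual lattices in $V$ that contain $u$.
\item[(b)] \textup{(AFL \cite{Z19,MZ,ZZ}.)} For $V=\BV$, the intersection $\CZ(u)\cap\CN^g$ is a proper scheme, and
\[
\del(\gamma,w)=-\Int(g,u)\log q,\qquad\Int(g,u):=\chi\big(\CN,\CO_{\CZ(u)}\otimes^{\mathbb L}\LN^g\big).
\]
\end{enumerate}
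\end{theorem}
Here $\CN^g$ is the intersection of the graph of $g$ with the diagonal, and $\LN^g$ is the derived tensor product of their structure sheaves.

\section{The derived fixed point cycle}
In this section $g\in G$ is regular and $E=F[g]$. So $\BV$ is free of rank one over $E$.

\subsection{The generic fiber}
\begin{proposition}\label{prop:gen}
The generic fiber of $\CN^g$ is discrete and reduced. Its geometric points $z_{\varphi,T}$ are indexed by the data $(i,\varphi,T)$ of Thm.~\ref{thm:B}\,\textup{(a)}. The point $z_{\varphi,T}$ has CM by $E_i$ through $\varphi$, and its Tate module is $T\subset\BV^{(i)}$.
\end{proposition}
\begin{proof}
Let $z\in\CN^g(O_K)$. Then $E$ acts on $X_z$ up to isogeny, and on $\fkl$ through some $\varphi\colon E\to C$. The subspace $W=\ker(\varphi)\BV$ is killed by $\per$, so it embeds isometrically into $T[1/p]$ by \eqref{eq:per}. Suppose that the local factor of $E$ through which $\varphi$ factors is not a field, or is not stable under the involution. Then $W^\perp\subset W$. Both $\BV$ and $T[1/p]$ have dimension $n$, so both would have the Witt class of $W/W^\perp$. This is impossible, because only one of them contains a self-dual lattice. Hence $z$ has CM by some $E_i$, and $T[1/p]\simeq\BV^{(i)}$ by \S\ref{ss:CM}.

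The Hodge filtration of $X_z$ is determined by the hyperplane $\ker(\BV\otimes C\to\fkl)$, hence by $\varphi$. The tangent space of the generic fiber of $\CN$ at $z$ consists of the linear maps from this hyperplane to $\fkl$. As $\varphi(g)$ is a simple eigenvalue, $g$ fixes no non-zero tangent vector. So $z$ is isolated and reduced.

For two fixed points with the same $\varphi$, the quasi-isogeny given by the framings respects the Hodge filtrations and therefore lifts. Once one such point is known, all of them are thus classified by their Tate modules, which are the $g$-stable self-dual lattices in $\BV^{(i)}$.

It remains to construct these points. By \cite[\S2.3]{Mi} there is, for each $\varphi$, a principally polarized strict $O_{F_0}$-module $X_1$ over some $O_K$ with the following properties. It has an $O_{E_i}$-action compatible with the polarization, its $O_F$-signature is $([E_i:F]-1,1)$, its reduction is supersingular, and $E_i$ acts on $\fkl$ through $\varphi$. Scale the polarization by an element of $E_{0,i}^\times$ so that $\Hom^\circ_{O_F}(\BE,X_{1,\BF})\simeq E_i\BV$. With $\BV'=(E_i\BV)^\perp$, the quasi-polarized group $X_1\times(\BV'\otimes\CE)$ then has an $E$-linear framing that respects the polarizations. Its rational Tate module is $\BV^{(i)}$. Each $g$-stable self-dual lattice $T$ yields a point of $\CN^g$ by \S\ref{ss:CM}.
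\end{proof}

\subsection{The cycle class}\label{ss:cycle}
\begin{lemma}\label{lem:adic}
The formal scheme $\CN^g$ is $\pi$-adic.
\end{lemma}
\begin{proof}
Otherwise there is a morphism $\Spf\BF[[t]]\to\CN^g$ that does not factor through $\CN_\red$. Let $X$ be the resulting $p$-divisible group over $\BF[[t]]$. Up to isogeny it is a product over the local factors $E'$ of $E$. The factor $X'$ has height $\dim_{\BQ_p}E'$, and $E'$ acts faithfully on it.

Filter the generic fiber of $X'$ by the powers of the principal maximal ideal of $E'$. The graded pieces are non-zero, and their heights are multiples of the degree of the residue field of $E'$ over $\BQ_p$. So each height equals this degree. The pieces are then isoclinic and isogenous to each other. Hence $X'$ is isoclinic, with the slope of its special fiber. By \cite[Thm.~2.1 and \S3]{OZ}, $X$ is isogenous to a constant group. By rigidity the framing is defined over $\Spec\BF[[t]]$. This scheme is reduced, so the morphism factors through $\CN_\red$, a contradiction.
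\end{proof}

Let $U\subset\CN$ be a quasi-compact open subset and $\CX=\CN^g\cap U$. By Prop.~\ref{prop:gen} and Lem.~\ref{lem:adic}, the flat part of $\CX$ is finite over $O_{\breve F}$. So the affine rings of $\CX$ are of finite type over $O_{\breve F}$. We may thus view $\CX$ as a scheme of finite type, with finitely many points added in characteristic zero and with the same coherent sheaves.

The normal cone $\mathfrak C$ of $\CX$ in $\CN$ has pure dimension $n$. It lies in the normal bundle of the diagonal, which has rank $n-1$. Intersecting with the zero section \cite[Ch.~6 and \S20.1]{Fu} gives
\[
[\LN^g]|_U:=0^![\mathfrak C]\in\Ch_1(\CX).
\]
All surfaces in $\CX$ are vertical, so this class has a well-defined horizontal part. By Prop.~\ref{prop:gen} it is the closure $\CN^g_\hor$ of the generic fiber. The rest defines the class $\CN^g_\ver|_U\in\Ch_1(U_\red)$.

\begin{lemma}\label{lem:int}
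For cyclic $u$ one has $\Int(g,u)=\CZ(u)\cdot\CN^g_\hor+\CZ(u)\cdot\CN^g_\ver$.
\end{lemma}
\begin{proof}
Choose $U\supset\CZ(u)\cap\CN^g$. The spectral sequence of the filtration by powers of the ideal of the diagonal gives $\LN^g=0^*[\CO_{\mathfrak C}]$ in the Grothendieck group of coherent sheaves on $\CX$. By homotopy invariance of Chow groups, this equals the class of the structure sheaves of the curves in $0^![\mathfrak C]$, counted with their multiplicities, up to classes of closed points. The additive function $\chi(\CO_{\CZ(u)}\otimes^{\mathbb L}-)$ vanishes on closed points and is the intersection number on curves.
\end{proof}

Now let $g$ be semisimple, and let $\Gamma$ be as in \S\ref{ss:per}. For $z\in\CN^g(\BF)$ the lattice $\Lambda(z)$ is $g$-stable. Lattices for an order in $E$ form finitely many $E^\times$-orbits, so there are finitely many $g$-stable vertex lattices modulo $\Gamma$. The cover by the $\CV(\Lambda)$ is locally finite and the stabilizer of each $\Lambda$ is compact. After replacing the $a_j$ by powers, we may and do assume that every point of $\CN^g$ has an open neighborhood that is disjoint from its non-trivial $\Gamma$-translates.

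The above construction then applies to the quasi-compact quotient $\Gamma\backslash\CN^g$. Integral closed subvarieties of its special fiber lift to $\CN_\red$, uniquely up to $\Gamma$. We obtain a class
\begin{equation}\label{eq:cg}
c(g)\in\Ch_1(\CN_\red)_\Gamma\qquad\text{with}\qquad\CN^g_\ver=\sum_{a\in\Gamma}a\,c(g).
\end{equation}

\section{Proof of the AFL for cycles}

\subsection{Proof of Thm.~\ref{thm:A}}
The intersection number of a horizontal curve with $\CZ(u)$ is the sum of $\nu_z(u)$ over its geometric generic points. Fix $i\in I$. Let $e_i$ and $f_i$ be the ramification index and inertia degree of $E_{0,i}/F_0$, so that there are $e_if_i$ embeddings $\varphi$. Write $u=u_i+u'$ with $u_i\in E_i\BV$, and $\BV^{(i)}=\BV_i^\natural\oplus\BV'$. By Prop.~\ref{prop:gen} and Thm.~\ref{thm:CM}, the points with CM by $E_i$ contribute
\begin{equation}\label{eq:sum}
f_i\sum_{k=0}^{v(u_i)}\frac{q_i^k}{1+q_i^{-1}}\int_{T_k}\ \sum_T1_T(t+u')\,dt
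\end{equation}
to $\CZ(u)\cdot\CN^g_\hor$. By matching, $(u_i,u_i)=b_i$ and hence $v(u_i)=v_i$.

For $t\neq0$ and $c=(t,t)$, the pair $(g,t+u')$ in $\BV^{(i)}$ matches $(\gamma,w^{i,c})$. By Thm.~\ref{thm:known}\,(a), the inner sum in \eqref{eq:sum} is $\Orb(\gamma,w^{i,c})$. If $c$ is not of the form $(t,t)$, then $(\gamma,w^{i,c})$ matches a pair in $\BV$, and its orbital integral vanishes.

Give $\fkd_i^{-1}$ volume one. The map $t\mapsto(t,t)$ sends a non-empty shell $\{v=k\}$, of volume $q_i^{-k}(1-q_i^{-2})$, uniformly onto a shell of volume $q_i^{-k}(1-q_i^{-1})$. So it carries $dt$ to $(1+q_i^{-1})\,dc$ on its image. Hence \eqref{eq:sum} equals
\[
f_i\sum_{k=0}^{v_i}\ \Avg_{c\in\varpi_i^k\fkd_i^{-1}}\Orb(\gamma,w^{i,c}).
\]
Summing over $i$ and using $f_i\log q=\log q_i$ gives the first identity of the theorem. The second follows from the first, Lem.~\ref{lem:int} and Thm.~\ref{thm:known}\,(b).\qed

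\subsection{Proof of Thm.~\ref{thm:B}}
Part (a) is Prop.~\ref{prop:gen}. For (b), the class $c(g)$ from \eqref{eq:cg} has the required intersection numbers by Thm.~\ref{thm:A}. By Cor.~\ref{cor:per} it is the only such class.

The argument for (c) is in the spirit of \cite{MiLC}. Removing finitely many closed points from $U$ does not change $\Ch_1(U_\red)$, so we may assume that $U$ does not meet $\CN^g_\hor$. Let $\CJ$ be an ideal of definition of $U$, and $\CI_g$ the ideal of $\CN^g$. By Lem.~\ref{lem:adic} we have $\CJ^m\subset\CI_g$ for some $m$. If $g'$ is close to $g$, then $g^{-1}g'$ lifts to an automorphism of the universal object modulo $\CJ^{2m+1}$, so $g$ and $g'$ agree there. Nakayama's lemma gives $\CI_{g'}=\CI_g$. The two maps from the conormal bundle of the diagonal to $\CI_g/\CI_g^2$ also agree. So $g$ and $g'$ define the same embedded cone over $U$, and the same class.\qed

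\subsection{Dimension three}
\begin{proof}[Proof of Cor.~\ref{cor:3}]
At the generic point of $\CV(\Lambda)$, the local ring of $\CN$ is regular of dimension two, and $\CN^g$ is an artinian subscheme cut out by two equations. So its length $m(\Lambda)$ is the coefficient of $\CV(\Lambda)$ in $\CN^g_\ver$. Only finitely many $m(\Lambda)$ are non-zero.

A vector $u$ of unit norm has anisotropic orthogonal complement. It therefore lies in exactly one vertex lattice $x$, which has type $1$. By (V4), $\theta_\Lambda(u)$ is $1$ for the $q+1$ neighbors $\Lambda$ of $x$, and $0$ otherwise. So Thm.~\ref{thm:A} gives $D(x)=\sum_{\Lambda\subset x}m(\Lambda)$. Let $M_j$ be the average of $m$ at distance $2j$ from a given $\Lambda$. The average of $D$ at distance $2j+1$ is then $M_j+qM_{j+1}$, and the sum in the corollary telescopes to $M_0=m(\Lambda)$.
\end{proof}

\begin{example}
Let $E_0/F_0$ be unramified cubic with $O_{E_0}=O_{F_0}[\alpha]$, and let $\BV=E=E_0F$ with the form $\tr_{E/F}(\pi x\ov y)$. Put $g=(1+\epsilon\pi\alpha)/(1-\epsilon\pi\alpha)$, where $\epsilon\in O_F^\times$ and $\ov\epsilon=-\epsilon$. Then
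\[
\CN^g_\ver=2\,\CV(O_E).
\]
Indeed, if $g$ fixes a curve $\CV(\Lambda)$ pointwise, then $(g-1)/\pi$ stabilizes $\Lambda$, which forces $\Lambda=O_E$. To find the multiplicity, let $R=O_{F_0}[\pi\alpha]$, let $P$ be the minimal polynomial of $\pi\alpha$, and put $Q=R/(u,u)P'(\pi\alpha)R$ whenever this generator lies in $R$. Unfolding the orbital integral gives
\[
-\del(\gamma,w)/\log q=\sum_j(-1)^{j+1}jN_j,
\]
where $N_j$ is the number of ideals of colength $j$ in $Q$. For $u\in\pi^{-1}O_E$ of unit norm we have $v(u)=-1$, so $\del^\hor=0$. The ring $Q$ is then principal of length $3$, and the multiplicity is $1-2+3=2$.

The vector $u=1$ gives an independent check of Thm.~\ref{thm:CM}. Now $Q$ has length $9$, one has $N_{9-j}=N_j$, and
\[
(N_0,\dots,N_4)=(1,\ 1,\ q+1,\ q^2+q+1,\ q^2+q+1).
\]
So $\Int(g,u)=5+3q-2q^2$. The vertical part contributes $2(1-q^2)$, which leaves $3(1+q)$. On the other hand, there are three embeddings $\varphi$. For each of them, Thm.~\ref{thm:CM} gives $\nu_z(u)=1$ for the $O_E$-stable lattice $T$, and $\nu_z(u)=1/(q^2-q+1)$ for each of the $q(q^2-q+1)$ other $g$-stable self-dual lattices. The total is again $3(1+q)$.
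\end{example}

\end{document}
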